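\documentclass[a4paper,12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}

\def\C{\mathbb C}
\def\Q{\mathbb Q}
\def\P{\mathbb P}
\def\H{\mathbb H}
\def\V{\mathbb V}
\def\g{\mathfrak g}

\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}

\begin{document}

\begin{center}
{\LARGE\bf Special components of small codimension of the Noether--Lefschetz locus}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We prove that the Noether--Lefschetz locus of surfaces of degree $d=6,7,8$ in $\P^3$ has only finitely many special components, as conjectured by Harris. For every $d\geq 6$ it has only finitely many components of codimension at most $d^3/1000$.
\end{abstract}

\section{Introduction}

This paper concerns a classical question on surfaces in $\P^3$ which carry unexpected curves. Let $S=\C[x_0,x_1,x_2,x_3]$, let $S_j$ be its part of degree $j$, and put $s_j=\dim S_j$. We denote by $U\subset S_d$ the set of forms $F$ for which the surface $X_F=\{F=0\}$ is smooth. Its geometric genus is
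$$
p=\binom{d-1}{3}.
$$
Let $\lambda\neq0$ be a primitive rational class of type $(1,1)$ on $X_F$. The nearby points of $U$ at which $\lambda$ remains of type $(1,1)$ form an analytic germ $N_\lambda$, defined by $p$ equations. Each irreducible component of $N_\lambda$ is a branch of an irreducible algebraic subvariety of $U$, see \cite{CDK}. We call these subvarieties, taken with their reduced structure, the \emph{components} of the Noether--Lefschetz locus. All the irreducible components of the set of surfaces with Picard number at least two are among them.

A component has codimension at most $p$. It is called \emph{special} if its codimension is smaller than $p$. For $d\geq4$ there are infinitely many components of codimension $p$ \cite{CHM}. \emph{Harris conjectured that there are only finitely many special ones.}

Voisin proved the conjecture for $d=5$ \cite{V89}. For $d=6,7$ she proved finiteness for those special components along which the equations of $N_\lambda$ define a reduced scheme \cite{V90}. She then found counterexamples in large degrees divisible by four \cite{V91}. For $d=8$, Movasati \cite{Mov} described a conjectural counterexample and supported it by computations at the Fermat surface. Baldi, Klingler and Ullmo \cite{BKU2} showed that in every degree the special components are not Zariski dense in $U$. Our first result settles the degrees $6$, $7$ and $8$.

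\begin{theorem}
\label{main1}
For $d=6,7,8$ the Noether--Lefschetz locus has only finitely many special components.
\end{theorem}

In particular the conjecture of \cite{Mov} is false, see the last section.

In large degree one may ask up to which codimension finiteness survives. The components of codimension at most $2d-7$ are known by the work of Green and Voisin \cite{Gr,V89}. Otwinowska \cite{Ot} studied the codimensions bounded by a fixed multiple of $d$, for $d$ large. Put
$$
c(d)=\max\left\{\binom{d+1}{2}-3,\ \frac{d^3}{1000}\right\}.
$$

\begin{theorem}
\label{main2}
For $d\geq6$ there are only finitely many special components of codimension at most $c(d)+1$.
\end{theorem}

Since $p<d^3/6$, the order of magnitude $d^3$ is the best possible. The constant $1/1000$ is not optimized, and our method does not decide Harris's conjecture for any $d\geq9$.

Both results come from a theorem on monodromy. Let $\H$ be the variation of Hodge structure on $U$ with fibers $H^2(X_F,\Q)_{\rm prim}$. By the \emph{algebraic monodromy group} we mean the identity component of the Zariski closure of the monodromy group.

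\begin{theorem}
\label{main3}
Let $d\geq6$ and let $Y\subset U$ be an irreducible closed subvariety of codimension at most $c(d)$. Over the smooth locus of $Y$ there is an orthogonal decomposition $\H=\V\oplus\mathbb A$ into rational subvariations, such that $\mathbb A$ is of type $(1,1)$ and the algebraic monodromy group of $\V$ is the special orthogonal group of its fiber.
\end{theorem}

Nothing is assumed about $Y$ except its codimension. We therefore have no vanishing cycles at our disposal, and we recover the monodromy from the tangent space of $Y$. The passage from large monodromy to non-density is the idea of \cite{BKU2}, where $Y=U$. Our use of linear syzygies comes from Donagi's symmetrizer lemma \cite{Do}. Our use of Hilbert functions of Gorenstein rings follows \cite{Gr,V89,Ot}.

The plan is as follows. Section \ref{jac} translates a splitting of the variation into a property of the Jacobian ring. Section \ref{quad} rules out such splittings in codimension at most $\binom{d+1}2-3$, and Section \ref{cubic} does so in codimension at most $d^3/1000$. In Section \ref{mono} we identify the monodromy group. Theorems \ref{main1} and \ref{main2} are deduced in Section \ref{proof}, and Section \ref{octic} returns to octic surfaces.

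\section{The Jacobian ring along a family of surfaces}
\label{jac}

Up to the end of Section \ref{mono}, $Y$ is as in Theorem \ref{main3} and $c$ is its codimension. For $6\leq d\leq500$ we have $d^3/1000\leq\binom{d+1}2-3$. Hence we are in one of the two ranges
$$
{\rm (I)}\quad c\leq\binom{d+1}{2}-3,\qquad\qquad {\rm (II)}\quad d>500,\ \ c\leq \frac{d^3}{1000}.
$$
Let $F$ be a smooth point of $Y$ and let $T\subset S_d$ be the tangent space of $Y$ at $F$. We write $J$ for the Jacobian ideal of $F$, and $R=S/J$.

The elements of $J$ are the polynomials $\xi F$, where $\xi=\sum\xi_i\partial_i$ is a polynomial vector field. By the degree of $\xi$ we mean that of the $\xi_i$. The partial derivatives of $F$ form a regular sequence, so
\begin{equation}
\label{syz}
\xi F=0,\ \ \deg\xi<d-1\quad\Longrightarrow\quad \xi=0.
\end{equation}
In particular $\dim J_{d-1+j}=4s_j$ for $j<d-1$. The ring $R$ is Gorenstein with socle degree $4d-8$.

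We recall Griffiths' description of $\H$, see \cite[Chapter 6]{Vbook}. Let $\mathcal E$ be the Euler field and $\Omega=i_{\mathcal E}(dx_0\wedge\dots\wedge dx_3)$. The residues of the forms $a\Omega/F^j$ identify $H^{2,0}$, $H^{1,1}_{\rm prim}$ and $H^{0,2}$ with $R_{d-4}=S_{d-4}$, $R_{2d-4}$ and $R_{3d-4}$. The derivative of the period map in the direction $t\in S_d$ is multiplication by $t$, up to non-zero constants. It vanishes only for $t\in J_d$, which is the $16$-dimensional tangent space to the ${\rm GL}_4$-orbit of $F$. We have
\begin{equation}
\label{numbers}
b:=\dim R_{2d-4}=4p+\binom{2d-2}{2},\qquad s_d=p+2d^2+2 .
\end{equation}

We use the following standard facts on the Hilbert function $h$ of a graded quotient $S/I$, see \cite[Chapter 4]{BH}. The first three follow from Macaulay's theorem and the fourth from Gotzmann's.
\begin{itemize}
\item[(a)] The ratio $h(j)/s_j$ is non-increasing.
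\item[(b)] If $h(i)\leq\binom{i+2}2$, then $h(j)\leq\binom{j+2}2$ for all $j\geq i$.
\item[(c)] If $h(i)\leq i$, then $h$ is non-increasing from degree $i$ on.
\item[(d)] If $0<h(i)=h(i+1)\leq i$, then the forms in $I_i$ have a common zero in $\P^3$.
\end{itemize}
If $S/I$ is Artinian Gorenstein with socle degree $\sigma$ and $g\notin I$ is homogeneous, then $S/(I:g)$ is Gorenstein with socle degree $\sigma-\deg g$. In particular its Hilbert function is symmetric.

\begin{proposition}
\label{size}
The image of $T\cdot S_{d-4}$ in $R_{2d-4}$ has dimension $m>\max\{3p,b/2\}$. Moreover $m\geq50$.
\end{proposition}

\begin{proof}
Let $\kappa$ be the codimension of $T\cdot S_{d-4}$ in $S_{2d-4}$, so that $m\geq b-\kappa$. We apply (a) and (b) to the ideal generated by $T$.

In range (I) with $d\geq7$, (b) gives $\kappa\leq\binom{2d-2}2<4p$. Hence $m\geq4p>\kappa$. For $d=6$, (a) gives $\kappa\leq18\cdot165/84<36$, while $b=85$ and $p=10$. In range (II), (a) gives $\kappa\leq8c<p$, hence $m>3p>\kappa$.
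\end{proof}

\begin{definition}\rm
A linear endomorphism $e$ of $S_{d-4}$ is \emph{compatible with $T$} if, for all $a_i\in S_{d-4}$ and $t_i\in T$,
$$
\sum a_it_i\in J\quad\Longrightarrow\quad\sum e(a_i)\,t_i\in J .
$$
\end{definition}

For instance, take an endomorphism of $H^2(X_F,\C)_{\rm prim}$ which preserves the Hodge decomposition and commutes with the action of $T$. Its restriction to $H^{2,0}$ is compatible with $T$.

For $\phi\in S_{d-3}$ let $\rho(\phi)$ be the rank of the multiplication $\phi:S_{d-1}\to R_{2d-4}$. For $\ell_1,\ell_2\in S_1$ and $w\in S_{d-5}$ put
\begin{equation}
\label{phi}
\phi_e(\ell_1,\ell_2,w)=\ell_2\,e(\ell_1w)-\ell_1\,e(\ell_2w)\ \in S_{d-3}.
\end{equation}

\begin{proposition}
\label{lowrank}
If $e$ is compatible with $T$, then every value $\phi$ of $\phi_e$ satisfies $\rho(\phi)\leq2c$.
\end{proposition}

\begin{proof}
The forms $s\in S_{d-1}$ with $\ell_1s\in T$ and $\ell_2s\in T$ make up a subspace of codimension at most $2c$. For such an $s$, the relation $(\ell_1w)(\ell_2s)-(\ell_2w)(\ell_1s)=0$ gives $\phi s\in J$.
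\end{proof}

\section{Compatible endomorphisms in quadratic codimension}
\label{quad}

We call a non-zero element of $J_{d-1}$ a \emph{polar} of $F$.

\begin{proposition}
\label{rank}
Let $d\geq6$. If $0\neq\phi\in S_{d-3}$ divides no polar, then $\rho(\phi)\geq d^2+d-5$.
\end{proposition}

\begin{proof}
The polars have no common zero in $\P^3$. So we can choose a basis $F_0,\dots,F_3$ of $J_{d-1}$ such that $K=(\phi,F_1,F_2,F_3)$ is a complete intersection. The ring $S/K$ has socle degree $4d-10$, and $F_0\notin K$ by hypothesis. Hence $S/(K:F_0)$ is Gorenstein with socle degree $3d-9$. Let $h$ be its Hilbert function.

The Koszul complex gives $\dim K_{2d-4}=s_{d-1}+3s_{d-3}-3$. Since $J+(\phi)=K+(F_0)$, we obtain
$$
\rho(\phi)=\dim K_{2d-4}+h(d-3)-4s_{d-3}=d^2-3+h(d-3).
$$
Suppose that $h(d-3)\leq d-3$. By (c) the function $h$ is non-increasing from degree $d-3$ on, and by symmetry $h(2d-6)=h(d-3)>0$. As $2d-6\geq d$, we get $0<h(d-1)=h(d)\leq d-1$. This contradicts (d), because $(K:F_0)_{d-1}$ contains $\phi S_2$, $F_1$, $F_2$ and $F_3$. Thus $h(d-3)\geq d-2$.
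\end{proof}

\begin{proposition}
\label{scalar}
In range {\rm (I)}, every endomorphism compatible with $T$ is a scalar.
\end{proposition}

\begin{proof}
Suppose that $\phi_e$ is not identically zero. For general $\ell_1,\ell_2,w$, the form (\ref{phi}) is non-zero and vanishes on the line $\ell_1=\ell_2=0$. Since $2c<d^2+d-5$, Propositions \ref{lowrank} and \ref{rank} show that it divides a polar. Thus a general line lies on a polar which is a product of two non-constant forms. Such a polar is singular along a curve.

The polars define a finite morphism $\P^3\to\P^3$. By Sard's theorem, the locus where its differential has rank $i$ has dimension at most $i$. The polars singular at a given point of this locus form a $\P^{2-i}$. So the pairs consisting of a polar surface and one of its singular points form a set of dimension at most $2$. Hence the polar surfaces singular along a curve form a family of dimension at most $1$. Each of them contains a family of lines of dimension at most $2$. The lines of $\P^3$ depend on four parameters, and we have a contradiction.

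Therefore $\phi_e=0$, and the rational function $e(a)/a$ is the same for all monomials $a$. Taking $a=x_0^{d-4}$ and $a=x_1^{d-4}$ shows that it is constant.
\end{proof}

\begin{remark}\rm
Proposition \ref{scalar} fails in codimension $2d^2+2$. Fix a general form $f(x_1,x_2,x_3)$ of degree $d$ and consider the surfaces $F=f+x_0^4g$, so that $T=x_0^4S_{d-4}$. Then $\partial_0F=x_0^3a$ for some $a\in S_{d-4}$, and $aT\subset J$. Every projection onto $\C a$ is compatible with $T$. To go further we shall have to use the Gauss--Manin connection itself.
\end{remark}

\section{Forms with an annihilator of low degree}
\label{cubic}

In this section we are in range (II), and $k=\lceil0.31\,d\rceil$. From $d>500$ we get $3k-2<d-1$ and
\begin{equation}
\label{est}
\begin{gathered}
0.00496\,d^3<s_k<0.0053\,d^3,\qquad s_{d-k}>0.054\,d^3,\qquad p>0.16\,d^3,\\
\frac{s_{3d-5-k}}{s_{2d-4}}\leq\left(\frac{3d-4-k}{2d-3}\right)^3<2.44 .
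\end{gathered}
\end{equation}
We say that a subspace $A\subset S_{d-4}$ is \emph{small} if $qA\subset J$ for some non-zero $q\in S_k$. In this case
\begin{equation}
\label{small}
\dim A\leq\dim J_{d-4+k}=4s_{k-3}<p/3 .
\end{equation}

\begin{proposition}
\label{common}
Let $\psi$ be a multilinear map with values in $S_{d-3}$, and suppose that each of its values $\phi$ satisfies $\rho(\phi)\leq d^3/500$. Then there is a non-zero $q\in S_k$ such that $q\phi\in J$ for all of them.
\end{proposition}

\begin{proof}
Let $\phi\neq0$ be a value of $\psi$ and let $h$ be the Hilbert function of $S/(J:\phi)$. The socle degree of this ring is $3d-5$, so $h(2d-4)=h(d-1)=\rho(\phi)$. By symmetry, (a) and (\ref{est}),
$$
h(k)=h(3d-5-k)\leq2.44\,\rho(\phi)<s_k .
$$
Hence $\phi=v_\phi F$ for a rational vector field $v_\phi=\xi/q$, with $0\neq q\in S_k$ and $\deg\xi=k-2$. We put $v_0=0$.

Consider a linear relation among at most three values of $\psi$, and form the same combination of the fields $v_\phi$. After clearing denominators we get a field of degree at most $3k-2<d-1$ which kills $F$. It is zero by (\ref{syz}). So $v_\phi$ depends only on $\phi$, and it is multilinear in the arguments of $\psi$.

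The fields $v_\phi$ therefore span a finite-dimensional space. Let $q$ be their least common denominator. Each prime factor of $q$ appears with its full multiplicity in the denominator of $v_\phi$ for general arguments. So $q$ is the reduced denominator of a single $v_\phi$, and $\deg q\leq k$. We multiply $q$ by a power of $x_0$ to make its degree $k$.
\end{proof}

\begin{proposition}
\label{idem}
Let $e$ be an idempotent compatible with $T$. Then its image or its kernel is small.
\end{proposition}

\begin{proof}
By Propositions \ref{lowrank} and \ref{common}, there is a non-zero $q\in S_k$ which multiplies all the forms (\ref{phi}) into $J$. Let $I=(x_0,\dots,x_3)^{d-4}$, and let
$$
P_2\to P_1\to P_0=S\otimes S_{d-4}\to I\to0
$$
be the beginning of its minimal resolution, which is linear. The module $P_1$ is generated by the syzygies $\ell_2\otimes\ell_1w-\ell_1\otimes\ell_2w$.

Define $\alpha:P_0\to S$ by $\alpha(1\otimes a)=q\,e(a)$. Then $\alpha$ sends $P_1$ into $J$. So there is a graded map $\beta$ from $P_1$ to the module $S^4$ of vector fields such that $\alpha(z)=\beta(z)F$ for $z\in P_1$. The generators of $P_2$ are sent by $\beta$ to fields of degree $k-1$ which kill $F$, hence to zero.

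Now ${\rm Ext}^1(I,S)={\rm Ext}^2(S/I,S)=0$. So $\beta$ is induced by a graded map $\tilde\beta:P_0\to S^4$. The map $z\mapsto\alpha(z)-\tilde\beta(z)F$ factors through $I$. As ${\rm Hom}(I,S)=S$, it is multiplication by some $u\in S_k$. We have shown that
$$
q\,e(a)-u\,a\in J\qquad\hbox{for all }a\in S_{d-4}.
$$
Thus $q-u$ multiplies the image of $e$ into $J$, and $u$ multiplies the kernel into $J$. At least one of these two forms is non-zero.
\end{proof}

\begin{proposition}
\label{flat}
Let $W$ be a complex subvariation of $\H_\C$ over an open ball in the smooth locus of $Y$. If $W^{2,0}$ is small at every point of the ball, then $W^{2,0}=0$.
\end{proposition}

\begin{proof}
Suppose that the holomorphic bundle $A=W^{2,0}$ is non-zero. After shrinking the ball, we can choose holomorphic functions of $F$ without zeros, $a\in A$ and $q\in S_k$, such that $qA\subset J$. Then
\begin{equation}
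\label{qa}
qa=\xi F
\end{equation}
for a unique field $\xi$ of degree $k-3$, which is also holomorphic in $F$.

Fix $F$, and denote by a dot the derivative in a direction $t\in T$. Let $M$ be the space of those $s\in S_{d-k}$ for which $t=qs$ belongs to $T$ and satisfies $\dot q=0$ and $\dot\xi=0$. By (\ref{est}) and (\ref{small}),
$$
\dim M\geq s_{d-k}-c-s_k-4s_{k-3}>4s_{k-3}\geq\dim A .
$$
For $s\in M$, differentiating (\ref{qa}) gives $q\dot a=\xi(qs)$. The Gauss--Manin derivative of $a\Omega/F$ in the direction $t$ is
$$
\frac{\dot a\,\Omega}{F}-\frac{(s\xi)(F)\,\Omega}{F^2}.
$$
By Griffiths' reduction of the pole order, this is cohomologous to $a'\Omega/F$, where
$$
a'=\dot a-{\rm div}(s\xi)=s\left(\frac{\xi(q)}{q}-{\rm div}\,\xi\right)=-sq\,{\rm div}(v),\qquad v=\frac{\xi}{q}.
$$
Since $W$ is flat, $a'\in A$. So the linear map $s\mapsto sq\,{\rm div}(v)$ sends $M$ into $A$. It is not injective, and therefore ${\rm div}(v)=0$.

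The coefficients of $v$ are homogeneous of degree $-3$. Hence $\eta=i_v\Omega$ descends to a $2$-form on $\P^3\setminus Q$, where $Q=\{q=0\}$. Cartan's formula gives $d\eta={\rm div}(v)\,\Omega=0$. The form $dF\wedge\Omega$ is divisible by $F$. Contracting it with $v$ and using $vF=a$, we see that
$$
\omega:={\rm Res}\,\frac{a\Omega}{F}=\eta\qquad\hbox{on }X_F\setminus Q .
$$

So the class of $\omega$ in $H^2(X_F\setminus Q,\C)$ lies in the image of $H^2(\P^3\setminus Q,\C)$. It also has weight $2$, since it comes from $H^2(X_F,\C)$. The weight $2$ part of $H^2(\P^3\setminus Q,\C)$ is the image of $H^2(\P^3,\C)$, which is zero. Restriction is strict for the weight filtration \cite{De1}, so the class of $\omega$ vanishes on $X_F\setminus Q$. It is thus a combination of the classes of the components of $X_F\cap Q$, and is of type $(1,1)$. This forces $a=0$, a contradiction.
\end{proof}

\section{The monodromy group}
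\label{mono}

We now prove Theorem \ref{main3}. Pass to a finite \'etale cover of the smooth locus of $Y$, so that the Zariski closure $G$ of the monodromy group is connected. Let $\g$ be its complex Lie algebra. We need the following general facts \cite{De1,De2,An}, \cite[Chapter III]{GGK}.
\begin{itemize}
\item The group $G$ is semisimple, and $\H_\C$ is a direct sum of complex subvariations which are irreducible under $G$.
\item At a very general point $F$, the group $G$ is normal in the Mumford--Tate group. The local lift of the period map stays in the $G(\mathbb R)$-orbit of the Hodge structure at $F$.
\end{itemize}
Let $E$ act by $1,0,-1$ on $H^{2,0},H^{1,1}_{\rm prim},H^{0,2}$. Then $E$ normalizes $\g$, and $T$ acts through the eigenspace $\g^{-1}$ of ${\rm ad}\,E$. By (\ref{numbers}),
\begin{equation}
\label{gminus}
\dim\g^{1}=\dim\g^{-1}\geq s_d-16-c=p+2d^2-14-c .
\end{equation}

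\begin{proposition}
\label{irred}
There is an orthogonal decomposition $\H=\V\oplus\mathbb A$ into rational subvariations, such that $\mathbb A$ is of type $(1,1)$ and the fiber $V$ of $\V_\C$ is irreducible under $G$.
\end{proposition}

\begin{proof}
Suppose that two of the irreducible summands of $\H_\C$ have non-zero $(2,0)$-part. The projection onto one of them is flat and preserves the Hodge decomposition. At each point it induces an idempotent $e\neq0,1$ of $S_{d-4}$ compatible with $T$.

In range (I) this contradicts Proposition \ref{scalar}. In range (II), the image or the kernel of $e$ is small at each point, by Proposition \ref{idem}. Each of the two alternatives defines a closed analytic set, so one of them holds on a whole ball. This contradicts Proposition \ref{flat}.

Hence a single summand $W$ contains $H^{2,0}$. Then $W^{1,1}$ contains the image of $T\cdot S_{d-4}$, and $\dim W^{1,1}>b/2$ by Proposition \ref{size}. So $W\cap\overline W\neq0$, and $W=\overline W$ by irreducibility. It follows that $\dim W>2p+b/2$, which is more than half of the rank of $\H$. Thus $W$ meets each of its conjugates under ${\rm Aut}(\C)$, and coincides with it. So $W$ is defined over $\Q$. Its orthogonal complement is of type $(1,1)$.
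\end{proof}

The monodromy of $\mathbb A$ is finite, so $G$ acts trivially on it and faithfully on $V$. In particular the decomposition is already defined over the smooth locus of $Y$. By Proposition \ref{size},
\begin{equation}
\label{V11}
\dim V^{1,1}>3p,\qquad 70\leq\dim V<d^3 .
\end{equation}
All derivations of $\g$ are inner. By Schur's lemma, $E$ differs on $V$ from an element of $\g$ by a scalar. Taking traces, we find $E\in\g$.

\begin{proposition}
The Lie algebra $\g$ is simple.
\end{proposition}

\begin{proof}
Write $\g=\bigoplus\g_i$ with $\g_i$ simple, and accordingly $V=\bigotimes V_i$ and $E=\sum E_i$. Each $V_i$ is self-dual. The eigenvalues of $E_i$ on $V_i$ differ by integers, and the lengths of the intervals which they span add up to $2$.

If two of these lengths equal $1$, the corresponding $E_i$ have eigenvalues $\pm1/2$ with equal multiplicities. Then $\dim V^{1,1}=2p$, contrary to (\ref{V11}).

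So we may assume $E=E_1$. Then $\g^{-1}\subset\g_1$. Write $V=V_1\otimes V'$ and suppose that $n=\dim V'\geq2$. An idempotent of $V'$ of rank $\lfloor n/2\rfloor$ commutes with $E$ and with $T$. It induces an idempotent of $S_{d-4}$ compatible with $T$, whose image and kernel both have dimension at least $p/3$. This contradicts Proposition \ref{scalar} in range (I), and Proposition \ref{idem} with (\ref{small}) in range (II). Hence $n=1$ and $\g=\g_1$.
\end{proof}

It remains to show that $V$ is the standard representation of an orthogonal Lie algebra.

\medskip
\noindent{\bf Range (I).} Here (\ref{gminus}) gives $\dim\g^{-1}>p$, so that
$$
{\rm tr}_V(E^2)=2p<{\rm tr}_\g\big(({\rm ad}\,E)^2\big).
$$
This says that the representation $V$ has index less than one. The irreducible representations of simple Lie algebras with this property are listed in \cite{AVE}. Up to duality, those of dimension greater than $64$ are:
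\begin{itemize}
\item the standard representations of the classical algebras;
\item the exterior and symmetric squares for $\mathfrak{sl}_n$;
\item the primitive exterior square $\Lambda^2_0\C^{2n}$ for $\mathfrak{sp}_{2n}$.
\end{itemize}
As $V$ is orthogonal, only the last case has to be excluded.

In that case let $\pm e_i$, with $e_1\geq\dots\geq e_n\geq0$, be the eigenvalues of $E$ on $\C^{2n}$. The numbers $e_i\pm e_j$ are integers and $e_1+e_2=1$. If $(e_i)=(\frac12,\dots,\frac12)$, then $p=\binom n2$ and $\dim V^{1,1}=n^2-1\leq3p$. If $(e_i)=(1,0,\dots,0)$, then $\dim\g^{-1}=2n-2=p$. Both are impossible.

\medskip
\noindent{\bf Range (II).} Now (\ref{gminus}) gives $\dim\g>d^3/4$. Hence $\g$ is classical, of rank $l>3000$, and
$$
\dim V<4\dim\g\leq4l(2l+1)<\binom l3 .
$$
Let $N$ be the standard representation of $\g$. Then $V$ must be a constituent of $N$, $N\otimes N$ or $N\otimes N^*$. Indeed, any other self-dual irreducible representation has a weight whose Weyl orbit has at least $\binom l3$ elements. In types $B,C,D$ one can take a spin weight, $\epsilon_1+\epsilon_2+\epsilon_3$ or $\epsilon_1+\dots+\epsilon_4$. In type $A$ one can take the middle fundamental weight or $\epsilon_1+\epsilon_2-\epsilon_l-\epsilon_{l+1}$.

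Suppose that $V\neq N$. Then $V^{2,0}$, the top eigenspace of $E$, is spanned by the products $a=y\cdot z$, where $y$ and $z$ run through two eigenspaces of $E$ in $N$ or $N^*$. The product is the symmetric, exterior or tensor product, according to the case. For such an $a$ we have
$$
\dim\g a\leq2\dim N<3d^{3/2}<d^3/1000,
$$
because $\binom{\dim N}2-1\leq\dim V<d^3$. So the multiplication $a:S_d\to R_{2d-4}$ has rank less than $c+d^3/1000$, and $\rho(x_0a)\leq d^3/500$.

Apply Proposition \ref{common} to the bilinear map $(y,z)\mapsto x_0\,(y\cdot z)$. We get $qx_0S_{d-4}\subset J$ for some non-zero $q\in S_k$. Hence $p\leq4s_{k-2}$, contrary to (\ref{est}). So $V=N$.

\medskip
In both ranges $\g=\mathfrak{so}(V)$, and Theorem \ref{main3} is proved. \qed

\section{Proof of Theorems \ref{main1} and \ref{main2}}
\label{proof}

Consider a polarized integral variation of Hodge structure on a smooth connected quasi-projective variety $B$, with period map $\Phi$. An irreducible closed subvariety $Z\subset B$ is called \emph{Hodge-special} if it is maximal among those with the same generic Mumford--Tate group. Let $D_Z$ be its Mumford--Tate domain. Such a $Z$ is \emph{atypical} if
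$$
\dim D_Z-\dim\Phi(Z)<\dim D_B-\dim\Phi(B).
$$
We use the following case of the geometric Zilber--Pink theorem of Baldi, Klingler and Ullmo.

\begin{theorem}[{\cite[Theorem 3.1]{BKU1}}]
\label{zp}
Suppose that the adjoint group of the generic Mumford--Tate group on $B$ is simple. Then the union of the atypical subvarieties $Z$ with $\dim\Phi(Z)>0$ is not Zariski dense in $B$.
\end{theorem}

Suppose that there are infinitely many special components $Z_i$ of codimension at most $c(d)+1$. Choose a Zariski closed set $Y\subset U$ which is minimal among those containing infinitely many of them. Then $Y$ is irreducible, and the $Z_i$ strictly contained in $Y$ are Zariski dense in $Y$. So $Y$ has codimension at most $c(d)$. It is invariant under ${\rm GL}_4$, because the $Z_i$ are.

Let $B$ be the smooth locus of $Y$, and let $\H=\V\oplus\mathbb A$ be given by Theorem \ref{main3}. The generic Mumford--Tate group of $\V$ contains the algebraic monodromy group, which is special orthogonal. Its adjoint group is therefore simple, and $D_B$ is a full component of the period domain of $\V$.

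Take one of the $Z_i\subsetneq Y$ which meets $B$, and put $Z=Z_i\cap B$. At a suitable point of $Z$ the germ of $Z$ equals some $N_\lambda$. Write $\lambda=\lambda'+\lambda''$ according to $\V\oplus\mathbb A$. The class $\lambda''$ stays of type $(1,1)$ on $B$. So near this point $Z$ is exactly the locus in $B$ where $\lambda'$ stays of type $(1,1)$. It follows that $\lambda'\neq0$ and that $Z$ is Hodge-special for $\V$.

The domain $D_Z$ is contained in the locus where $\lambda'$ is of type $(1,1)$, which has codimension $p$ in $D_B$. The period maps of $\V$ and $\H$ have the same differential, with kernel $J_d$. Hence $\dim\Phi(B)=\dim B-16$ and $\dim\Phi(Z)=\dim Z-16>0$. As $Z_i$ is special, $\dim B-\dim Z<p$. Therefore
$$
\dim D_Z-\dim\Phi(Z)\leq\dim D_B-p-\dim\Phi(Z)<\dim D_B-\dim\Phi(B).
$$
So $Z$ is atypical. These subvarieties are Zariski dense in $B$, which contradicts Theorem \ref{zp}. This proves Theorem \ref{main2}.

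For $d=6,7,8$, a special component has codimension at most $p-1=9,19,34$, while $c(d)+1=19,26,34$. Theorem \ref{main1} follows. \qed

\section{Octic surfaces}
\label{octic}

For $d=8$ we have $p=35$, and Theorem \ref{main1} has the following local consequence.

\begin{corollary}
\label{pencil}
Let $\lambda_1,\lambda_2$ be linearly independent primitive rational classes of type $(1,1)$ on a smooth octic surface. For all but finitely many $r\in\Q$, every irreducible component of $N_{\lambda_1+r\lambda_2}$ of codimension less than $35$ is contained in $N_{\lambda_1}\cap N_{\lambda_2}$.
\end{corollary}

\begin{proof}
There are finitely many special components, and each has finitely many branches at the given point. A branch which is contained in $N_{\lambda_1+r\lambda_2}$ for two values of $r$ is contained in $N_{\lambda_1}\cap N_{\lambda_2}$.
\end{proof}

In \cite{Mov}, $\lambda_1$ and $\lambda_2$ are the primitive classes of a line and of a complete intersection of type $(3,3)$, the two curves being disjoint. The intersection $N_{\lambda_1}\cap N_{\lambda_2}$ has codimension $32$. The conjecture made there is that, for all but finitely many $r$, the loci $N_{\lambda_1+r\lambda_2}$ are distinct subvarieties of codimension $31$. By Corollary \ref{pencil}, only finitely many of these loci can have a component of codimension $31$. For every other $r$, up to finitely many exceptions, the only components of codimension less than $35$ are those of $N_{\lambda_1}\cap N_{\lambda_2}$.

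\end{document}
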